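\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{trm}{Theorem}[section]
\newtheorem{lm}[trm]{Lemma}
\newtheorem{prop}[trm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[trm]{Definition}
\newtheorem{rmk}[trm]{Remark}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mg}{\mathcal{M}_g}

\begin{document}

\title[Brill--Noether varieties and linearly normal curves]{Brill--Noether varieties of special curves and irreducibility of the Hilbert scheme of linearly normal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a general curve of a codimension $c$ subvariety of $\Mg$, every Brill--Noether variety has either the expected dimension or dimension less than $c$. It follows that the universal Brill--Noether variety is irreducible whenever $\rho(g,r,d)\geq 0$. This establishes Severi's irreducibility assertion for linearly normal curves: for every $r\geq 3$, the smooth linearly normal curves of degree $d$ and genus $g$ in $\mathbb{P}^r$ form an irreducible family throughout the Brill--Noether range.
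\end{abstract}

\maketitle

\section{Introduction}

For integers $g\geq 2$, $r\geq 0$ and $d\leq g+r$, the universal Brill--Noether variety is the locus
\[ \mathcal{W}^r_{g,d}=\left\{[C,L]\ |\ [C]\in\Mg,\ L\in\Pic^d(C),\ h^0(C,L)\geq r+1\right\} \]
in the universal Picard variety. Its fibre over $[C]$ is $W^r_d(C)$, whose expected dimension is $\rho(g,r,d)=g-(r+1)(g-d+r)$.

The fibre over a general curve is well understood, see \cite{GH}, \cite{Gie} and \cite{FL}. To understand $\mathcal{W}^r_{g,d}$ itself, one has to know how far the dimension of the fibre can jump along a subvariety of $\Mg$. We give a bound that is valid for all $g$, $r$ and $d$. The empty set is assigned dimension $-1$.

\begin{trm}\label{main}
Let $Z\subseteq\Mg$ be an irreducible subvariety of codimension $c$. If $[C]$ is a general point of $Z$, then
\[ \dim W^r_d(C)\leq\max\left\{\rho(g,r,d),\ c-1\right\}. \]
\end{trm}

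For $c=0$ this is the Brill--Noether theorem. The loci of curves of given gonality show that $c-1$ cannot be replaced by $c-2$, see Remark \ref{sharp}. The bound is exactly what is needed to exclude components of $\mathcal{W}^r_{g,d}$ lying over special curves.

\begin{trm}\label{universal}
If $\rho(g,r,d)\geq 0$, then $\mathcal{W}^r_{g,d}$ is irreducible of dimension $3g-3+\rho(g,r,d)$.
\end{trm}

Our main application concerns the Hilbert scheme $\mathcal{H}_{d,g,r}$ of smooth, irreducible, nondegenerate curves of degree $d$ and genus $g$ in $\mathbb{P}^r$. Severi \cite{Sev} asserted, with an incomplete proof, that it is irreducible when $\rho(g,r,d)\geq 0$. Ein proved this for $r=3,4$ and $d\geq g+r$ in \cite{Ein1} and \cite{Ein2}, and the analogous problem for plane curves was treated in \cite{AC}. For large $r$ the assertion is false, as shown by examples of Harris and Keem, see \cite{Ein2} and \cite{Ke94}.

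The extra components in these examples consist of curves embedded by incomplete linear series. It has been suggested, see \cite[p.~489]{CS}, that Severi's assertion should be read as a statement about the open subset $\mathcal{H}^{L}_{d,g,r}$ of linearly normal curves. In this form it has been verified in special ranges, mostly for small index of speciality $g-d+r$, see \cite{BFK} and \cite{Ke22}. The general case is posed as an open question in \cite[Section 2]{Ke26}. We settle it.

\begin{trm}\label{severi}
Let $g\geq 2$, $r\geq 3$ and $d\leq g+r$ satisfy $\rho(g,r,d)\geq 0$. Then $\mathcal{H}^{L}_{d,g,r}$ is irreducible of dimension $(r+1)d-(r-3)(g-1)$ and dominates $\Mg$.
\end{trm}

By the Riemann--Roch theorem there are no linearly normal curves with $d>g+r$, so Theorem \ref{severi} covers the whole Brill--Noether range.

We prove Theorem \ref{main} by degeneration. Nothing is known about $Z$ apart from its dimension, so the first step is to find useful curves in its closure. We show that $Z$ contains large families of curves mapping to abelian surfaces, using a density argument of the kind employed by Colombo and Pirola in \cite{CP}. We then specialize the surface to a product of elliptic curves, as Bryan and Leung do for enumerative purposes in \cite{BL}. The limit is an elliptic curve with at least $g-c-1$ tails attached at general points.

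We have no control over the tails. However, if $\dim W^r_d(C)\geq c$, an intersection argument in the Jacobian produces a limit line bundle which is so general that each tail either plays no role or behaves like an elliptic tail. The theory of limit linear series of Eisenbud and Harris \cite{EH86} then reduces the problem to a pointed curve of genus one. We work over $\CC$ throughout.

\section{Properties of subvarieties of large dimension}\label{sec2}

In this section $Z\subseteq\Mg$ is an irreducible subvariety of codimension $c\leq g-3$. We determine the Hodge classes that persist along $Z$ and construct the degeneration. Both results rest on the following observation. For a subspace $U\subseteq H^0(C,\omega_C)$, we write $U\cdot H^0(C,\omega_C)$ for the image of $U\otimes H^0(C,\omega_C)$ in $\Sym^2H^0(C,\omega_C)$.

\begin{lm}\label{pencil}
Let $C$ be a nonhyperelliptic curve of genus $g\geq 3$ and let $N\subseteq H^0(C,\omega_C^2)$ be a subspace of dimension at most $g-2$. There is a $2$-dimensional subspace $U\subseteq H^0(C,\omega_C)$ for which the multiplication map
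\[ U\cdot H^0(C,\omega_C)\longrightarrow H^0(C,\omega_C^2)/N \]
is injective.
\end{lm}

\begin{proof}
Let $D$ be a general effective divisor of degree $g-2$ and put $U=H^0(C,\omega_C(-D))$. By the general position theorem for the canonical curve, $|\omega_C(-D)|$ is a base point free pencil. The base point free pencil trick identifies the kernel of
\[ U\otimes H^0(C,\omega_C)\longrightarrow H^0(C,\omega_C^2(-D)) \]
with $H^0(C,\OO_C(D))$. This space has dimension one, so the kernel is $\wedge^2U$. Finally, $N\cap H^0(C,\omega_C^2(-D))=0$ because $D$ is general of degree at least $\dim N$.
\end{proof}

Choose a smooth irreducible locally closed subvariety $B$ of a fine moduli space of curves with level structure, mapping onto a dense subset of $Z$. As $\dim Z\geq 2g$, we may assume that $B$ parametrizes only nonhyperelliptic curves. Fix $b\in B$ and let $C=C_b$. Put $H=H^1(C,\ZZ)$, with intersection form $\psi$ and Hodge decomposition $H_\CC=H^{1,0}\oplus H^{0,1}$.

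The derivative of the period map assigns to $\xi\in T_bB$ a map $H^{1,0}\to H^{0,1}$. We extend it by zero on $H^{0,1}$ and obtain an element of $\mathfrak{sp}(H_\CC)$, again denoted by $\xi$. The codifferential of the period map is the multiplication map
\[ \Sym^2H^0(C,\omega_C)\longrightarrow T_b^\vee B=H^0(C,\omega_C^2)/N, \]
where $N$ is the conormal space of $B$, of dimension $c$. For the plane $U\subseteq H^{1,0}$ given by Lemma \ref{pencil}, restriction to $U$ is therefore a surjection
\begin{equation}\label{onto}
T_bB\twoheadrightarrow\left\{u\in\operatorname{Hom}(U,H^{0,1})\ |\ \psi(v,u(w))=\psi(w,u(v))\textrm{ for all }v,w\in U\right\}.
\end{equation}

We identify $H^{2k}(\Pic^d(C),\ZZ)$ with $\wedge^{2k}H$ and denote by $\theta\in\wedge^2H$ the class of the theta divisor. For classes of degree two, the next result is closely related to \cite{CGT}.

\begin{prop}\label{hodge}
Let $\varphi\in\wedge^{2k}H$ be a class whose parallel transport has type $(k,k)$ at every point of $B$ near $b$. Then $\varphi$ is a multiple of $\theta^k$.
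\end{prop}

\begin{proof}
Let $G$ be the identity component of the stabilizer of $\varphi$ in $\mathrm{Sp}(H_\CC)$ and let $\mathfrak{g}$ be its Lie algebra. The invariants of the symplectic group in the exterior algebra are generated by $\theta$, so it is enough to prove that $\mathfrak{g}=\mathfrak{sp}(H_\CC)$. Since $\varphi$ is flat and stays of type $(k,k)$, it is annihilated by every $\xi\in T_bB$. Since $\varphi$ is real, it is also annihilated by the conjugates $\overline{\xi}$.

Let $v_1,v_2$ be a basis of $U$. We claim that $\mathfrak{g}\cdot(v_1,v_2)$ has codimension at most one in $H_\CC\oplus H_\CC$. By \eqref{onto}, it contains a hyperplane of $H^{0,1}\oplus H^{0,1}$. Choose $0\neq v\in U$ with $\psi(v_1,\overline{v})=0$. By \eqref{onto} there is a $\xi\in T_bB$ with $\xi v_1=0$ and $\xi v_2=\overline{v}$. For every $\eta\in T_bB$ we have
\[ [\overline{\eta},\xi]\cdot(v_1,v_2)=(0,\overline{\eta v}). \]
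Again by \eqref{onto}, the vectors $\eta v$ fill $H^{0,1}$. Hence $\mathfrak{g}\cdot(v_1,v_2)$ contains $0\oplus H^{1,0}$ and, by symmetry, $H^{1,0}\oplus 0$. This proves the claim.

It follows that any two $G$-invariant polynomials on $H_\CC\oplus H_\CC$ are algebraically dependent. By homogeneity, every invariant of bidegree $(2,2)$ is a multiple of $\psi^2$. As $\mathfrak{sp}(H_\CC)\cong\Sym^2H_\CC$ is self-dual, this says that every $G$-equivariant endomorphism of $\mathfrak{sp}(H_\CC)$ is a scalar.

The algebra $\mathfrak{g}$ is stable under complex conjugation and under conjugation by the Weil operator, which fixes $\varphi$. It is therefore stable under the adjoint $X\mapsto X^*$ for the Hodge metric. Consequently, the projection of $\mathfrak{sp}(H_\CC)$ onto $\mathfrak{g}$ that is orthogonal for $\operatorname{tr}(XY^*)$ is $G$-equivariant. This projection is nonzero, so it is the identity.
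\end{proof}

We now describe the curves to which we degenerate.

\begin{defi}
An \emph{elliptic curve with tails} is a stable curve $E\cup Y_1\cup\ldots\cup Y_m$, where $E$ is smooth of genus one, the $Y_i$ are pairwise disjoint connected nodal curves, and $Y_i$ meets $E$ in a single point $y_i$. We denote by $g_i\geq 1$ the arithmetic genus of $Y_i$.
\end{defi}

\begin{prop}\label{degeneration}
Let $E$ be an elliptic curve and let $p_1,\ldots,p_{g-c}\in E$ be distinct points. The closure $\overline{Z}\subseteq\overline{\mathcal{M}}_g$ contains an elliptic curve with tails $E\cup Y_1\cup\ldots\cup Y_m$ with $m\geq g-c-1$ such that, for $1\leq i\leq g-c-1$, the point $y_i$ is one of the $p_j$ and $Y_i$ has a component of positive geometric genus.
\end{prop}

\begin{proof}
Replace $B$ by a small ball around $b$, so that all the groups $H^1(C_{b'},\ZZ)$ are identified with $H$. Let $\mathcal{P}$ be the manifold of pairs $(b',U')$, where $U'$ is a plane in $H^{1,0}(C_{b'})$, and consider the map
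\[ \pi\colon\mathcal{P}\longrightarrow IG(2,H_\CC),\qquad (b',U')\longmapsto U' \]
to the Grassmannian of isotropic planes. The tangent space of the target at $U$, modulo $\operatorname{Hom}(U,H^{1,0}/U)$, is the right hand side of \eqref{onto}. Hence $\pi$ is a submersion at $(b,U)$. There is thus a neighbourhood $\Omega$ of $U$ over which every fibre of $\pi$ contains a manifold of dimension
\[ (3g-3-c)+2(g-2)-(4g-5)=g-2-c. \]

Next we choose a lattice. The space $(U\oplus\overline{U})\cap H_\RR$ is symplectic of dimension four. Every nearby $4$-dimensional subspace of $H_\RR$ is its image under an element of $\mathrm{Sp}(H_\RR)$ close to the identity, so its complexification contains a plane belonging to $\Omega$. Take a nearby rational subspace, and a basis $w_1,\ldots,w_4\in H$ of it with $w_1$ primitive and $\psi(w_1,w_2)=0$. Let $w\in H$ satisfy $\psi(w_1,w)=1$. For $n\gg0$ the lattice
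\[ \Lambda=\langle w_1,\ nw_2+w,\ w_3,\ w_4\rangle \]
still spans a nearby subspace. The form $\psi$ is unimodular on $\Lambda_1=\langle w_1,nw_2+w\rangle$, so there is an orthogonal decomposition $\Lambda=\Lambda_1\oplus\Lambda_2$.

Let $\mathfrak{H}$ be the Siegel space of weight one Hodge structures on $\Lambda$ polarized by $\psi$. We view its points as planes $U'\subseteq\Lambda_\CC$. Each of them defines an abelian surface $A_{U'}$ with $H^1(A_{U'},\ZZ)=\Lambda$. The restriction of $\psi$ to $\Lambda$ is a class $\beta\in(\wedge^2\Lambda)^\vee=H_2(A_{U'},\ZZ)$, and this class is primitive. By construction, $\Omega\cap\mathfrak{H}$ is a nonempty open subset of $\mathfrak{H}$.

Fix $U'\in\Omega\cap\mathfrak{H}$. For $(b',U')\in\mathcal{P}$, the inclusion $\Lambda\subseteq H^1(C_{b'},\ZZ)$ is a morphism of Hodge structures, so it is induced by a map $C_{b'}\to A_{U'}$ of class $\beta$. Varying $b'$ and composing with translations, we see that the maps of class $\beta$ from curves in $Z$ to $A_{U'}$ form a family of dimension at least $g-c$. As $\beta$ is primitive, each of these maps is birational onto its image, and is thus determined by its image. Passing through a general point imposes one condition on a positive-dimensional family of integral curves on a surface. Hence one of the images passes through $g-c$ general points of $A_{U'}$.

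Let $S$ be the quotient of $\mathfrak{H}$ by a neat subgroup of finite index in $\mathrm{Sp}(\Lambda,\psi)$. It is an irreducible quasi-projective variety and carries a universal abelian surface $\mathcal{A}\to S$. Consider the $(g-c)$-pointed stable maps of genus $g$ and class $\beta$ to the fibres of $\mathcal{A}$ whose unmarked source has its stable model in $\overline{Z}$. They are parametrized by a stack that is proper over $S$, so the evaluation map has Zariski closed image in the $(g-c)$-th fibre power of $\mathcal{A}$. This image contains all the fibres over a nonempty Euclidean open subset of $S$. The evaluation map is therefore surjective.

Let $E'$ be an elliptic curve not isogenous to $E$. The decomposition $\Lambda=\Lambda_1\oplus\Lambda_2$ shows that $E\times E'$ is a fibre of $\mathcal{A}$, with $\beta$ of degree one over $E$. Choose distinct points $q_1,\ldots,q_{g-c}\in E'$, and a stable map as above sending the marked points to the points $(p_j,q_j)$.

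Exactly one component of the source dominates $E$, and it maps isomorphically onto $E$. Its image is $E\times\{q\}$ for some $q\in E'$. Each connected component of the union of the remaining components maps into one fibre $\{y\}\times E'$, so it is attached to $E$ at the single point $y$. We have $q_j\neq q$ for at least $g-c-1$ indices $j$. For each of them there is a tail attached at $p_j$ whose image contains both $(p_j,q)$ and $(p_j,q_j)$. Some component of this tail dominates $E'$, and hence has positive geometric genus. The stable model of the unmarked source is the required curve.
\end{proof}

\section{Limit linear series on elliptic curves with tails}

Let $\mathcal{C}\to\Delta$ be a family of stable curves of genus $g$ over a smooth pointed algebraic curve $(\Delta,0)$. We assume that $C_t$ is smooth for $t\neq0$ and that $C_0=E\cup Y_1\cup\ldots\cup Y_m$ is an elliptic curve with tails, so that $\sum g_i=g-1$. We shrink $\Delta$ and make finite base changes without changing the notation. Let $J\to\Delta$ be the relative Jacobian of line bundles of multidegree zero. It is a smooth group scheme, its formation commutes with base change, and
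\[ J_0=\Pic^0(E)\times\Pic^0(Y_1)\times\ldots\times\Pic^0(Y_m),\qquad\dim\Pic^0(Y_i)=g_i. \]
For a section $x$ of $J$, we denote by $x_i$ the component of $x(0)$ in $\Pic^0(Y_i)$.

The tails need not be of compact type, so we will only use the aspect of a linear series on $E$. By a \emph{horizontal divisor} we mean an integral combination of sections of $\mathcal{C}\to\Delta$. Every divisor on the generic fibre is of this form after a base change. Linear equivalence and $h^0$ of horizontal divisors refer to the generic fibre. We fix a horizontal canonical divisor $K$, and a section $o$ through a point of $E$ different from the $y_i$.

For a horizontal divisor $M$, let $M^{(i)}$ be the part formed by the sections that meet $Y_i$, and put
\[ \tau(M)=\Big(M-\sum_{i}M^{(i)}\Big)\Big|_E+\sum_{i}\deg(M^{(i)})\,y_i. \]
This is a divisor on $E$ of the same degree as $M$.

\begin{lm}\label{twist}
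Let $M$ be a horizontal divisor.
\begin{enumerate}
\item If $M$ has degree zero and its class extends to a section $x$ of $J$, then the class of $M^{(i)}-\deg(M^{(i)})\,o$ extends to a section $x'$ of $J$ with $x'_i=x_i$.
\item If $M$ is the divisor on the generic fibre of a rational function $u$ with neither a zero nor a pole along $E$, then $\dv(u|_E)=\tau(M)$.
\item If $M$ is the divisor on the generic fibre of a rational section $\alpha$ of $\omega_{\mathcal{C}/\Delta}$ with neither a zero nor a pole along $E$, then the meromorphic $1$-form $\alpha|_E$ has divisor $\tau(M)-\sum 2g_iy_i$.
\end{enumerate}
\end{lm}

\begin{proof}
We pass to the minimal resolution of $\mathcal{C}$, which does not change $J$, and denote by $\widetilde{Y}_i$ the preimage of $Y_i$. A divisor $\Phi$ supported on the central fibre and not involving $E$ decomposes as $\sum\Phi_i$, with $\Phi_i$ supported on $\widetilde{Y}_i$. We have $\Phi_i\cdot\widetilde{Y}_i=-\Phi_i\cdot E$.

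In (1), the section $x$ is represented by $\OO(M+\Phi)$ for some such $\Phi$. The line bundle $\OO(M^{(i)}-\deg(M^{(i)})\,o+\Phi_i)$ has the same restriction to $\widetilde{Y}_i$, is trivial on the other tails, and has total degree zero. It therefore has multidegree zero, and it defines $x'$.

In (2), the divisor of $u$ on the surface is $M+\Phi$. It has degree zero on $\widetilde{Y}_i$, so the order of $u|_E$ at $y_i$ is $\Phi_i\cdot E=\deg M^{(i)}$.

In (3), the divisor $M+\Phi$ of $\alpha$ has degree $2g_i-1$ on $\widetilde{Y}_i$. Hence $\alpha|_E$ has order $\deg M^{(i)}-2g_i+1$ at $y_i$ as a section of $\omega_E(\sum y_i)$. Its order as a $1$-form is one less.
\end{proof}

The next lemma is the only information we need about the tails.

\begin{lm}\label{bad}
For $1\leq i\leq m$ and $j=1,2$ there is a closed algebraic subset $\Sigma_i^j\subseteq\Pic^0(Y_i)$ of codimension at least $j$ with the following property, which persists after any base change. Let $M$ be a horizontal divisor of degree $d$ such that the class of $M-d\,o$ extends to a section $x$ of $J$ with $x_i\notin\Sigma^j_i$. Then every effective horizontal divisor $D$ equivalent to $M$ or to $K-M$ satisfies
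\[ \deg D^{(i)}\geq g_i-j+1. \]
\end{lm}

\begin{proof}
For $t\neq0$ consider the points of $J_t$ of the form
\[ F-\deg(F)\,o\qquad\textrm{or}\qquad K^{(i)}-F-\deg(K^{(i)}-F)\,o, \]
where $F$ is an effective divisor on $C_t$ of degree at most $g_i-j$. As $t$ varies they form an algebraic set of dimension at most $g_i-j+1$, which is empty if $g_i<j$. Its closure in $J$ meets $J_0$ in a set of dimension at most $g_i-j$. We define $\Sigma_i^j$ to be the closure of the projection of this set to $\Pic^0(Y_i)$.

Suppose that $\deg D^{(i)}\leq g_i-j$. We apply Lemma \ref{twist}(1) to $D-d\,o$ if $D\sim M$, and to $K-D-d\,o$ if $D\sim K-M$. The resulting section $x'$ is of the above form, with $F=D^{(i)}$. Hence $x_i=x_i'\in\Sigma_i^j$, a contradiction.
\end{proof}

We call a pointed elliptic curve $[E,y_1,\ldots,y_s]$ \emph{Brill--Noether general} if every $g^{a-1}_e$ on $E$, with ramification weights $w_i$ at the points $y_i$, satisfies
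\begin{equation}\label{adjusted}
w_1+\ldots+w_s\leq\rho(1,a-1,e)=1-a(a-e).
\end{equation}
A very general pointed elliptic curve has this property by \cite[Theorem 4.5]{EH86}. The property is preserved when some of the points are forgotten.

\begin{prop}\label{count}
Assume that $[E,y_1,\ldots,y_s]$ is Brill--Noether general, where $s\leq m$. Let $M$ be a horizontal divisor of degree $d$ with $h^0(M)\geq r+1$, such that the class of $M-d\,o$ extends to a section $x$ of $J$. If $x_i\notin\Sigma_i^2$ for $i\leq s$ and $x_i\notin\Sigma_i^1$ for $i>s$, then
\[ (r+1)(g-d+r)\leq s+1. \]
\end{prop}

\begin{proof}
Put $P=y_1+\ldots+y_s$ and $L=\OO_E(\tau(M)-\sum_{i=1}^mg_iy_i)$. On the generic fibre consider the rational functions $u$ with $\dv(u)+M\geq0$ and the rational differentials $\alpha$ with $\dv(\alpha)-M\geq0$. In each of these two vector spaces, the elements without a pole along $E$ form a lattice over $\OO_{\Delta,0}$. Restricting them to $E$ gives complex vector spaces $V$ and $V'$ of the same dimensions. By Riemann--Roch, $\dim V\geq r+1$ and $\dim V'\geq g-d+r$.

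By Lemma \ref{bad}, every effective divisor $D$ equivalent to $M$ or to $K-M$ satisfies $\tau(D)\geq\sum g_iy_i-P$. Parts (2) and (3) of Lemma \ref{twist} now give
\[ V\subseteq H^0(E,L(P)),\qquad V'\subseteq H^0(E,\omega_E\otimes L^{-1}(P)). \]
For $u$ and $\alpha$ in the two lattices, the form $u\alpha$ is holomorphic on the nearby smooth fibres. A small loop around $y_i$ on $E$ deforms to a separating loop on these fibres, so the integral of $u\alpha$ over it vanishes. Passing to the limit, we find that $(u\alpha)|_E$ has residue zero at $y_i$.

For $i\leq s$, the residue at $y_i$ is a perfect pairing between the $2$-dimensional spaces
\[ L(y_i)/L(-y_i)\qquad\textrm{and}\qquad(\omega_E\otimes L^{-1})(y_i)/(\omega_E\otimes L^{-1})(-y_i). \]
Let $\ell_i$ be the image of $V$ in the first space. We have just seen that the image of $V'$ in the second is contained in $\ell_i^\perp$. Let $A\subseteq H^0(E,L(P))$ be the space of all sections whose image lies in $\ell_i$ for every $i\leq s$. Define $A'\subseteq H^0(E,\omega_E\otimes L^{-1}(P))$ in the same way, using the spaces $\ell_i^\perp$. Their dimensions satisfy $a\geq r+1$ and $a'\geq g-d+r$. Serre duality gives an exact sequence
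\[ 0\to H^0(E,L(-P))\to A\to\bigoplus_{i=1}^s\ell_i\to H^1(E,L(-P))\to(A')^\vee\to0. \]
Hence $a-a'=\deg L-s+\sum\dim\ell_i$, and the degree of $L(P)$ is
\[ e=a-a'+\sum_{i=1}^s(2-\dim\ell_i). \]

Let $w_i$ be the ramification weight of the linear series $(L(P),A)$ at $y_i$. If $\dim\ell_i=0$, all its sections vanish twice at $y_i$, so $w_i\geq2a$. If $\dim\ell_i=1$, its vanishing sequence is at least $(0,2,3,\ldots,a)$, so $w_i\geq a-1$. Thus $w_i\geq a(2-\dim\ell_i)-1$ in all cases, and \eqref{adjusted} yields
\[ 0\leq1-a(a-e)-\sum_{i=1}^sw_i=1-aa'+\sum_{i=1}^s\big(a(2-\dim\ell_i)-w_i\big)\leq1-aa'+s. \qedhere \]
\end{proof}

It remains to find a limit line bundle satisfying the hypotheses of Proposition \ref{count}.

\begin{prop}\label{meet}
Let $k\geq1$ and assume that each of $Y_1,\ldots,Y_{k-1}$ has a component of positive geometric genus. Let $W\subseteq J\setminus J_0$ be a closed algebraic subset. Assume that for every $t\neq0$ the fibre $W_t$ supports a cycle whose class is a nonzero multiple of $\theta^k$. Then, after a base change, there is a section $x$ of $J$ with $x(t)\in W$ for $t\neq0$, such that $x_i\notin\Sigma_i^2$ for $i\leq k-1$ and $x_i\notin\Sigma_i^1$ for $i\geq k$.
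\end{prop}

\begin{proof}
The group $H^1(C_0,\ZZ)$ is the direct sum of $H^1(E,\ZZ)$ and the groups $H^1(Y_i,\ZZ)$, and the summands are orthogonal for the cup product. Moreover, $H^1(Y_i,\ZZ)$ surjects onto the first cohomology of the normalization of $Y_i$. We can therefore choose two classes with intersection number one on each of the curves $E,Y_1,\ldots,Y_{k-1}$. Call these classes $\gamma_1,\ldots,\gamma_{2k}$. For small $t$ we pull them back under the collapsing map $C_t\to C_0$, which preserves their intersection numbers.

For all small $t$, including $t=0$, we have $J_t=H^1(C_t,\OO_{C_t})/H^1(C_t,\ZZ)$. The real linear combinations of the classes $\gamma_l$ define a homomorphism $(\RR/\ZZ)^{2k}\to J_t$ that depends continuously on $t$. Denote its image by $T_t$. For $t\neq0$ the class $\theta$ is given by the intersection form on $H^1(C_t,\ZZ)$, so the integral of $\theta^k$ over $(\RR/\ZZ)^{2k}$ equals $\pm k!$.

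The projection of $T_0$ to $\Pic^0(Y_i)$ has real dimension at most two for $i\leq k-1$, and it is a point for $i\geq k$. On the other hand, $\Sigma_i^2$ has real codimension at least four and $\Sigma_i^1$ is a proper closed subset. We can thus choose $z(0)\in J_0$ such that the projection of $z(0)+T_0$ avoids $\Sigma_i^2$ for $i\leq k-1$ and avoids $\Sigma_i^1$ for $i\geq k$. Extend $z(0)$ to a local holomorphic section $z$ of $J$.

For small $t\neq0$, the cycle supported on $W_t$ has nonzero intersection number with the translated torus. Hence $W_t$ meets $z(t)+T_t$. By compactness, the closure of $W$ contains a point of $z(0)+T_0$. Take an irreducible algebraic curve in this closure passing through that point and not contained in $J_0$. Its normalization gives the required base change and section.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $f$ be the dimension of $W^r_d(C)$ for a general $[C]\in Z$. We assume that $f\geq c$ and prove that $f\leq\rho(g,r,d)$. If $r=0$ or $g-d+r\leq1$, then a nonempty $W^r_d(C)$ has the expected dimension on every curve. We may therefore assume that $r\geq1$ and $g-d+r\geq2$ and, by Serre duality, that $d\leq g-1$. Clifford's theorem gives $2r\leq d$. Martens' inequality $\dim W^r_d(C)\leq d-2r$, see \cite[Chapter IV, Theorem 5.1]{ACGH}, then gives $c\leq f\leq g-3$. The results of Section \ref{sec2} thus apply to $Z$.

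Put $k=g-f$. After shrinking $B$, the variety $W^r_d(C_b)$ has dimension $f$ for all $b\in B$ and, by generic flatness, the sum of the classes of its $f$-dimensional components is locally constant. This class is nonzero and of type $(k,k)$. By Proposition \ref{hodge} it is a nonzero multiple of $\theta^k$.

Let $[E,p_1,\ldots,p_{g-c}]$ be Brill--Noether general and let $C_0$ be the curve given by Proposition \ref{degeneration}. The image of $B$ contains a dense open subset of $Z$, so $C_0$ is the central fibre of a family $\mathcal{C}\to\Delta$ whose other fibres are parametrized by points of $B$. The assumption $f\geq c$ says precisely that
\[ k-1\leq g-c-1. \]
Hence each of $Y_1,\ldots,Y_{k-1}$ has a component of positive geometric genus, and $[E,y_1,\ldots,y_{k-1}]$ is Brill--Noether general.

We apply Proposition \ref{meet} with $W_t=W^r_d(C_t)-d\,o(t)$. After a further base change, the resulting section is the class of $M-d\,o$ for a horizontal divisor $M$ with $h^0(M)\geq r+1$. Proposition \ref{count} with $s=k-1$ gives $(r+1)(g-d+r)\leq k$, that is, $f\leq\rho(g,r,d)$.
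\end{proof}

\begin{rmk}\label{sharp}
For $2\leq n\leq\frac{g+1}{2}$, the locus of $n$-gonal curves has codimension $c=g-2n+2$ in $\Mg$. Adding $c-1$ base points to the $g^1_n$ gives a family of dimension $c-1$ in $W^1_{g-n+1}(C)$, whereas $\rho(g,1,g-n+1)=c-2$. The bound in Theorem \ref{main} is therefore attained on all these loci.
\end{rmk}

\section{Linearly normal curves in the Brill--Noether range}

We regard $\mathcal{W}^r_{g,d}$ as a closed substack of the universal Picard variety over the moduli stack of curves, which is smooth of dimension $4g-3$. We use the following classical results, valid for $\rho=\rho(g,r,d)\geq0$.

\begin{enumerate}
\item[(a)] The locus $\mathcal{W}^r_{g,d}$ is determinantal, and each of its components has dimension at least $3g-3+\rho$, see \cite[Chapter XXI]{ACG}.
\item[(b)] Exactly one component of $\mathcal{W}^r_{g,d}$ dominates $\Mg$, and it has dimension $3g-3+\rho$. For $\rho>0$ this holds because $W^r_d(C)$ is irreducible of dimension $\rho$ on a general curve, by \cite{GH}, \cite{Gie} and \cite{FL}. For $\rho=0$ it is the transitivity of the monodromy on the finite set $W^r_d(C)$, proved in \cite{EH87}.
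\item[(c)] If $C$ is general, then a general $L\in W^r_d(C)$ satisfies $h^0(C,L)=r+1$, see \cite[Chapter IV, Lemma 3.5]{ACGH}. If moreover $r\geq3$, then $L$ is very ample, see \cite{EH83}.
\end{enumerate}

\begin{proof}[\textbf{Proof of Theorem \ref{universal}}]
Let $\mathcal{W}$ be an irreducible component of $\mathcal{W}^r_{g,d}$ and let $c$ be the codimension of its image $Z$ in $\Mg$. By (a), a general $[C]\in Z$ satisfies $\dim W^r_d(C)\geq\rho+c$. Theorem \ref{main} gives
\[ \rho+c\leq\max\left\{\rho,\ c-1\right\}. \]
As $\rho\geq0$, this forces $c=0$. Every component thus dominates $\Mg$, and we conclude by (b).
\end{proof}

\begin{rmk}
When $\rho(g,r,d)<0$, Theorem \ref{main} gives $\dim\mathcal{W}^r_{g,d}\leq3g-4$. The analogue of Theorem \ref{severi} is false in this range, see the examples in \cite{Ke26}.
\end{rmk}

\begin{proof}[\textbf{Proof of Theorem \ref{severi}}]
Let $\mathcal{W}^\circ\subseteq\mathcal{W}^r_{g,d}$ be the open substack of pairs $[C,L]$ for which $L$ is very ample and $h^0(C,L)=r+1$. By (c) it is nonempty and dominates $\Mg$. By Theorem \ref{universal} it is irreducible of dimension $3g-3+\rho$. The bases of $H^0(C,L)$, taken up to a scalar, form a principal $\mathrm{PGL}_{r+1}$-bundle over $\mathcal{W}^\circ$. Sending a basis to the image of the corresponding embedding defines a morphism from this bundle to $\mathcal{H}^L_{d,g,r}$ that is bijective on points. Hence $\mathcal{H}^L_{d,g,r}$ is irreducible, dominates $\Mg$, and has dimension
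\[ 3g-3+\rho+r(r+2)=(r+1)d-(r-3)(g-1). \qedhere \]
\end{proof}

\begin{thebibliography}{ACGH85}

\bibitem[AC83]{AC} E. Arbarello and M. Cornalba, \emph{A few remarks about the variety of irreducible plane curves of given degree and genus}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[ACG11]{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[ACGH85]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Volume I}, Springer, 1985.

\bibitem[BFK20]{BFK} E. Ballico, C. Fontanari and C. Keem, \emph{On the Hilbert scheme of linearly normal curves in $\mathbb{P}^r$ of relatively high degree}, J. Pure Appl. Algebra 224 (2020).

\bibitem[BL99]{BL} J. Bryan and N. C. Leung, \emph{Generating functions for the number of curves on abelian surfaces}, Duke Math. J. 99 (1999).

\bibitem[CGT92]{CGT} C. Ciliberto, G. van der Geer and M. Teixidor i Bigas, \emph{On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom. 1 (1992).

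\bibitem[CP90]{CP} E. Colombo and G. P. Pirola, \emph{Some density results for curves with non-simple Jacobians}, Math. Ann. 288 (1990).

\bibitem[CS89]{CS} C. Ciliberto and E. Sernesi, \emph{Families of varieties and the Hilbert scheme}, in: Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989.

\bibitem[EH83]{EH83} D. Eisenbud and J. Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).

\bibitem[EH86]{EH86} D. Eisenbud and J. Harris, \emph{Limit linear series: basic theory}, Invent. Math. 85 (1986).

\bibitem[EH87]{EH87} D. Eisenbud and J. Harris, \emph{Irreducibility and monodromy of some families of linear series}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[Ein86]{Ein1} L. Ein, \emph{Hilbert scheme of smooth space curves}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Ein87]{Ein2} L. Ein, \emph{The irreducibility of the Hilbert scheme of smooth space curves}, in: Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Part 1, 1987.

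\bibitem[FL81]{FL} W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981).

\bibitem[GH80]{GH} P. Griffiths and J. Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. 47 (1980).

\bibitem[Gie82]{Gie} D. Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. 66 (1982).

\bibitem[Kee94]{Ke94} C. Keem, \emph{Reducible Hilbert scheme of smooth curves with positive Brill--Noether number}, Proc. Amer. Math. Soc. 122 (1994).

\bibitem[Kee22]{Ke22} C. Keem, \emph{On the Hilbert scheme of linearly normal curves in $\mathbb{P}^r$ with small index of speciality}, Indag. Math. 33 (2022).

\bibitem[Kee26]{Ke26} C. Keem, \emph{Hilbert scheme of smooth projective curves of unexpected dimension \& existence of a component with less than the expected number of moduli}, arXiv:2601.02235.

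\bibitem[Sev21]{Sev} F. Severi, \emph{Vorlesungen \"uber algebraische Geometrie}, Teubner, 1921.

\end{thebibliography}

\end{document}
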